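\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Geo}{Geo}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\irr}{irr}
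\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\title{An anabelian theorem for affine curves in differential Galois theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth affine curve over an algebraically closed field of characteristic zero is determined, as a scheme, by an abstract proalgebraic group: the differential Galois group of the family of all its linear differential equations of exponential geometric origin.
\end{abstract}

\section{Introduction}

By the Riemann-Hilbert correspondence, the category of regular singular differential equations on a complex curve only depends on the topology of the curve. It is a basic question what happens over another algebraically closed field $k$ of characteristic zero, or for another natural family of equations. Let $\Gamma_S$ be the differential Galois group of all regular singular equations over $k(z)$ with singularities in a finite set $S$. Serafini and Wibmer \cite{SW} proved that every linear algebraic group with $|S|-1$ generators is a quotient of $\Gamma_S$. For countable $k$, Bell and Wibmer \cite{BW} then proved that $\Gamma_S$ is the free proalgebraic group on $|S|-1$ generators. So $\Gamma_S$ remembers the number of singularities but not their position. Admitting all irregular equations does not change this: over $\C$, their description by Stokes data only involves the genus and the number of punctures.

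In this article we show that the equations coming from algebraic geometry behave in the opposite way. Call an equation \emph{geometric} if it is built, by tensor operations, subquotients and extensions, from the Gauss-Manin equations satisfied by integrals $\int e^f\omega$ with $f$ and $\omega$ algebraic (Definition~\ref{def:geo}). Examples are the Picard-Fuchs equations, the Airy equation and the Bessel equations of rational order. These are the equations attached to exponential motives (\cite{Ko}, \cite{FJ}). For a smooth connected affine curve $X$ over $k$, let $\Pi_X$ be the differential Galois group of the family of all geometric equations without singularities on $X$.

\begin{theorem}[Theorem \ref{thm:main} and Corollary \ref{cor:groups}]\label{thm:intro}
Let $X$ and $X'$ be smooth connected affine curves over an algebraically closed field $k$ of characteristic zero. Every isomorphism of proalgebraic groups $\Pi_X\simeq\Pi_{X'}$ canonically induces an isomorphism of schemes $X\simeq X'$. For $k=\C$, the groups $\Pi_X$ and $\Pi_{X'}$ are isomorphic if and only if the schemes $X$ and $X'$ are isomorphic.
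\end{theorem}

An isomorphism of schemes may act nontrivially on $k$, and the last assertion shows that this cannot be avoided. The groups carry no additional structure such as a Galois action, a Hodge structure or a set of inertia subgroups. For the projective line the theorem takes the following form.

\begin{corollary}[Corollary \ref{cor:line}]
Let $S$ and $S'$ be non-empty finite subsets of $\P^1(\C)$. The groups $\Pi_{\P^1\smallsetminus S}$ and $\Pi_{\P^1\smallsetminus S'}$ are isomorphic if and only if $S'$ is obtained from $S$ by a field automorphism of $\C$ and a M\"obius transformation.
\end{corollary}

For example, the sets $S=\{0,1,\infty,a\}$ with $a=2,3,4,\ldots$ give pairwise non-isomorphic groups. Both results also hold for the larger family of equations \emph{of Laplace type}, where the integrand may contain a solution of any regular singular system. For $X=\P^1\smallsetminus S$, the group of this family has $\Gamma_S$ as a quotient. Thus, closing the regular singular equations under Laplace integrals turns a topological invariant into a complete invariant. There is also a version over arbitrary fields of characteristic zero (Corollary \ref{cor:anyfield}).

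Theorem \ref{thm:intro} has a model in characteristic $p$, where wild ramification plays the role of irregularity. Harbater \cite{Ha} asked whether an affine curve over an algebraically closed field of characteristic $p$ is determined by its \'etale fundamental group, and Tamagawa \cite{Ta} proved this for curves of genus zero over $\overline{\mathbb{F}}_p$. Our theorem answers the corresponding question in characteristic zero for all affine curves. Over $\C$, Wang \cite{Wa} recently obtained an anabelian theorem for projective hyperbolic curves from the proalgebraic completion of the fundamental group, but it requires the $\C^\times$-action of non-abelian Hodge theory as part of the data.

The proof has three steps. First, the index formula expresses the irregularity of an equation in terms of the group. Applied in rank one, this recovers the punctures and an additive group of polar parts, in the spirit of Tamagawa's use of ramification invariants. Second, we show that the exponential factors of a geometric equation with group $\SL_2$, irregular at every puncture, are $\pm\sqrt{h}$ for a \emph{global} function $h$ whose zeros have multiplicities divisible by some $m\geq 3$. For this we deform the equation by rescaling $f$, an operation familiar from irregular Hodge theory (\cite{Sa}), and apply a structure theorem of Loray, Pereira and Touzet \cite{LPT}. The idea of combining that theorem with a ramification count to control algebraic isomonodromic deformations is taken from \cite{DL}. Third, we show that an additive map that preserves pole orders and sends squares to polar parts of this form comes from a morphism of rings.

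The argument needs irregular singularities. We do not know whether the Picard-Fuchs equations alone determine the curve.

\section{The reconstruction of affine curves}

The letters $k$ and $k'$ denote algebraically closed fields of characteristic zero. A ``curve'' is smooth, connected and affine unless stated otherwise. For a curve $X$ over $k$ we write $K=k(X)$ for its function field, $\overline{X}$ for its smooth completion and $S=\overline{X}\smallsetminus X$ for its set of punctures. Primed letters refer to a second curve $X'$ over $k'$. A ``tensor equivalence'' is an additive symmetric monoidal equivalence. It is not required to be linear, but between tannakian categories it is automatically exact and semilinear with respect to the induced isomorphism of the fields $\End(\one)$.

\medskip

After fixing notation and defining the two families of equations, we carry out the second and the third of the steps described above. The first step is part of the proof of the main theorem.

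\subsection{Connections and their irregularity}

General references for this section are \cite{vdPS} and \cite{Ka}. We identify connections on $X$ with differential modules over $K$ all of whose singularities lie in $S$. They form a tannakian category, with unit object $\one$, which is neutralized by the fibre at a point of $X$. For a function $f$ we write $E^f$ for the rank one connection $d+df$.

Let $s\in\overline{X}$ and let $\tau\in K$ be a uniformizer at $s$. We extend the valuation $\ord$ of $K_s=k((\tau))$ to the algebraic closure of $K_s$. The symbol $O(a)$ stands for an element of order at least $\ord(a)$. We write $a\equiv b$ if $a=b+O(1)$, and we call the class of $a$ modulo $O(1)$ its \emph{polar part}. The \emph{pole order} $\pol_s(a)=\max(0,-\ord(a))$ only depends on the polar part, and it is zero exactly if the polar part is zero.

Over a finite extension of $K_s$, a differential module $M$ of rank $n$ is a direct sum of modules $E^q\otimes R_q$ with $R_q$ regular singular. The polar parts $q_{s,1},\ldots,q_{s,n}$ that occur, counted with multiplicity, are the \emph{exponential factors} of $M$ at $s$. The \emph{irregularity} of a connection $M$ on $X$ is
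\[
\irr(M)=\sum_{s\in S}\sum_{i=1}^n\pol_s(q_{s,i}).
\]
The groups $\Hom(\one,M)$ and $\Ext^1(\one,M)$ in the category of connections on $X$ are the de Rham cohomology groups of $M$. If $g$ is the genus of $\overline{X}$, the index formula (\cite[II.6.21]{De}) therefore reads
\begin{equation}\label{eq:index}
\dim\Hom(\one,M)-\dim\Ext^1(\one,M)=\rk(M)\,(2-2g-|S|)-\irr(M).
\end{equation}

Composition series, singularities, exponential factors and differential Galois groups are compatible with extensions of the algebraically closed field of constants. The identity component of the differential Galois group does not change under finite extensions of $K$.

\subsection{Exponential Gauss-Manin equations}

Let $Z$ be a smooth quasi-projective variety over $k$ with a dominant morphism to $X$. Let $R$ be a regular singular integrable connection on $Z$ and let $f\in\cO(Z)$. We write $H^i(Z,R,f)$ for the $i$-th de Rham cohomology group of $R\otimes E^f$ on the generic fibre $Z_K$. It is finite dimensional over $K$, because direct images preserve holonomicity. With the Gauss-Manin connection it is a differential module over $K$.

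\begin{definition}\label{def:geo}
A connection $M$ on $X$ is \emph{of Laplace type} if each composition factor of $M$ is a composition factor of a tensor product of modules $H^i(Z,R,f)$ and their duals. It is \emph{geometric} if, in addition, all the connections $R$ can be taken to be trivial.
\end{definition}

We obtain full subcategories $\Geo(X)\subseteq\Lap(X)$ of the category of connections on $X$. They are closed under tensor products, duals, subquotients and extensions. In particular, (\ref{eq:index}) remains true if $\Ext^1$ is computed in either of them. Their tannakian groups are denoted by $\Pi_X$ and $\Pi_X^{\Lap}$. Taking $Z=X$, we see that $E^f$ is geometric for every $f\in\cO(X)$ and that every regular singular connection is of Laplace type. We only need one further example.

\begin{lemma}\label{lem:weber}
For every non-constant $u\in\cO(X)$ there is a geometric connection $M_u$ of rank two on $X$ with differential Galois group $\SL_2$ and with exponential factors $\pm u^2$ at every $s\in S$.
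\end{lemma}
\begin{proof}
The equation $y''=4x^2y$ defines a connection on $\A^1$ with trivial determinant and exponential factors $\pm x^2$ at infinity. A rational solution of the Riccati equation $r'+r^2=4x^2$ would be of the form $\pm2x+\sum_{i=1}^n(x-a_i)^{-1}$, and the constant term at infinity would give $2+4n=0$. So the connection is irreducible. Its group is connected because $\A^1$ is simply connected. Hence the group is $\SL_2$.

Let $M_u$ be the pullback along $u\colon X\to\A^1$. It remains to see that $M_u$ is geometric. Take $Z=X\times\A^1$, with coordinate $v$ on the second factor, and $f=-\frac12v^4+2uv^2-u^2$. Then $H^1(Z,\one,f)$ is the cokernel of $\partial_v+f_v$ on $K[v]$, with basis $[1],[v],[v^2]$. If $\nabla$ denotes the action of $\frac{d}{du}$, then $\nabla[1]=[2v^2-2u]$ and
\[
\nabla^2[1]=[(2v^2-2u)^2-2]=[4u^2-2(1+vf_v)]=4u^2[1].
\]
Thus $[1]$ and $[v^2]$ span a submodule isomorphic to $M_u$.
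\end{proof}

\subsection{Rescaling}

In this section $k=\C$. We show that an irreducible connection of Laplace type has an algebraic isomonodromic deformation in which all exponential factors are multiplied by a parameter. The first lemma is a formal consequence of the irregular Riemann-Hilbert correspondence.

\begin{lemma}\label{lem:betti}
Let $c$ be a positive real number and $\sigma$ an automorphism of $\C$. There is a $\sigma$-semilinear tensor autoequivalence $T_{c,\sigma}$ of the category of differential modules over $K$ that preserves the set of singularities, multiplies all exponential factors by $c$ and satisfies
\[
T_{c,\sigma}\big(H^i(Z,R,f)\big)\simeq H^i(Z,R^\sigma,cf).
\]
Here $R^\sigma$ is the regular singular connection whose monodromy is the $\sigma$-conjugate of that of $R$.
\end{lemma}
\begin{proof}
By the theorem of Deligne and Malgrange (\cite[Chapter IV]{Ma}), connections on a dense open subset $U\subseteq X$ are equivalent to local systems on $U(\C)$ with Stokes filtrations at the points of $\overline{X}\smallsetminus U$. These filtrations are indexed by polar parts, which are ordered in each direction by the growth of their real parts. Multiplication by $c$ preserves these orders. We define $T_{c,\sigma}$ by relabelling $q$ as $cq$ and twisting the scalars of the local system by $\sigma$. This is a tensor autoequivalence compatible with shrinking $U$. It preserves the regular points, as these are the points with trivial local monodromy and vanishing exponential factors.

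For the last property we use the enhanced de Rham functor (\cite[Section 9]{DK}). On a complex manifold $\mathcal{W}$, it embeds the derived category of holonomic $\mathcal{D}$-modules fully faithfully into the category of enhanced ind-sheaves, which live on $\mathcal{W}\times\R$. It commutes with proper direct images. Let $\mu$ be the autoequivalence of the target category that multiplies the real coordinate $t$ by $c$ and twists the scalars by $\sigma$. It also commutes with direct images.

Choose a smooth projective compactification $\overline{Z}\to\overline{X}$ of $Z\to X$ whose boundary is a divisor, and regard $R\otimes E^f$ as a meromorphic connection on $\overline{Z}$. By \emph{loc.\ cit.}, its enhanced de Rham complex is given by a formula that only involves the local system of $R$ and the subset $\{t=\operatorname{Re}f\}$ of $Z(\C)\times\R$. So $\mu$ maps it to the enhanced de Rham complex of $R^\sigma\otimes E^{cf}$. The same is then true for the two direct images on $\overline{X}$.

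Replace $Z$ by the preimage of a small enough $U$. As connections on $U$ have no $\Ext^2$, both direct images are then direct sums of shifted meromorphic connections, whose generic fibres are the modules in the statement. On a curve, the enhanced de Rham complex of a meromorphic connection is glued from the exponential factors by means of the monodromy and the Stokes matrices (\cite{DK2}). So $\mu$ acts on it as $T_{c,\sigma}$. The claim now follows from full faithfulness.
\end{proof}

Let $\lambda$ be an indeterminate, $\Lambda$ an algebraic closure of $\C(\lambda)$ and $\Lambda(X)$ the function field of $X_\Lambda$. Let $\delta$ be the derivation of $\Lambda(X)$ that is zero on $K$ and satisfies $\delta(\lambda)=\lambda$. Fix a non-zero $\C$-derivation of $K$, extend it $\Lambda$-linearly and write $\nabla$ for its action on a differential module $N$ over $\Lambda(X)$. A \emph{lift of $\delta$} to $N$ is an additive map $D\colon N\to N$ that commutes with $\nabla$ and satisfies $D(ba)=\delta(b)a+bD(a)$ for $b\in\Lambda(X)$ and $a\in N$. These notions, and the next lemma, make sense with any algebraically closed field of characteristic zero in place of $\C$.

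\begin{lemma}\label{lem:lift}
If $\delta$ lifts to $N$, then $\delta$ lifts to every composition factor of $N$.
\end{lemma}
\begin{proof}
Let $D$ be a lift and $A\subseteq N$ an irreducible submodule. Set $A_{-1}=0$ and $A_j=A+DA+\cdots+D^jA$. By the Leibniz rule, $A_j$ is a submodule and $D^j$ induces a surjective morphism $A\to A_j/A_{j-1}$. This morphism is zero or an isomorphism. Let $n\geq1$ be minimal with $A_n=A_{n-1}$. For $a\in A$ there is a unique $D'a\in A$ with
\[
D^na-D^{n-1}(D'a)\in A_{n-2}.
\]
The map $D'$ is additive and commutes with $\nabla$. Modulo $A_{n-2}$, the element $D^n(ba)$ equals $bD^na+n\delta(b)D^{n-1}a$. Therefore $D'(ba)=bD'a+n\delta(b)a$, and $\frac1nD'$ is a lift of $\delta$ to $A$. The submodule $A_{n-1}$ is stable under $D$ and all its composition factors are isomorphic to $A$. We conclude by induction, applied to $N/A_{n-1}$.
\end{proof}

\begin{lemma}\label{lem:deform}
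Let $M$ be an irreducible connection of Laplace type on $X$ with differential Galois group $G$. There is a connection $M_\lambda$ on $X_\Lambda$, of the same rank, such that
\begin{enumerate}[(i)]
\item the differential Galois group of $M_\lambda$ is $G_\Lambda$,
\item the exponential factors of $M_\lambda$ at each $s\in S$ are $\lambda$ times those of $M$,
\item $\delta$ lifts to the differential module $M_\lambda$ over $\Lambda(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By definition, $M$ is a composition factor of a tensor product $N$ of modules $H^{i_j}(Z_j,R_j,f_j)$ and their duals. All these data are defined over a countable algebraically closed subfield $k_0$ of $\C$. Let $\Lambda_0\subseteq\Lambda$ be the algebraic closure of $k_0(\lambda)$. Replacing each $f_j$ by $\lambda f_j$ gives a differential module $N_\lambda$ over $\Lambda_0(X)$. The Gauss-Manin connection in the direction of $\lambda$ is a lift of $\delta$ to $N_\lambda$.

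Choose a positive real number $c$ that is transcendental over $k_0$, and a $k_0$-embedding $\Lambda_0\to\C$ with $\lambda\mapsto c$. By Lemma \ref{lem:betti}, the base change of $N_\lambda$ along this embedding is $T_{c,\mathrm{id}}(N)$. So $T_{c,\mathrm{id}}(M)$ is the base change of a composition factor of $N_\lambda$. By Lemma \ref{lem:betti}, this composition factor has no singularities on $X_{\Lambda_0}$ and satisfies (i) and (ii) over $\Lambda_0$. By Lemma \ref{lem:lift}, it satisfies (iii). Its base change along $\Lambda_0\subseteq\Lambda$ is the required $M_\lambda$.
\end{proof}

\subsection{Equations of order two}

We return to an arbitrary $k$. Let $P(X)=\bigoplus_{s\in S}K_s/k[[\tau]]$ be the group of unramified polar parts at the punctures.

\begin{definition}\label{def:special}
An element $(q_s)_{s\in S}$ of $P(X)$ is \emph{special} if there are an integer $m\geq3$ and a non-zero $h\in\cO(X)$ such that
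\begin{itemize}
\item the multiplicity of every zero of $h$ on $X$ is divisible by $m$, and
\item for every $s\in S$, $q_s$ is the polar part of a square root of $h$ in $K_s$.
\end{itemize}
\end{definition}

For a connection $N$ of rank two, let $\ad N$ be the connection on its traceless endomorphisms. Recall that $N$ and $N'$ are projectively birationally equivalent if $N'$ is generically a twist of $N$ by a connection of rank one. In this case $\ad N$ and $\ad N'$ are generically isomorphic. We will use the irregular case of a theorem of Loray, Pereira and Touzet.

\begin{theorem}[{\cite[Theorem E]{LPT}}]\label{thm:LPT}
Let $\mathcal{M}$ be an irregular flat meromorphic $\mathfrak{sl}_2$-connection on a smooth complex projective variety $\mathcal{W}$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item After pullback along a generically finite morphism, $\mathcal{M}$ is projectively birationally equivalent to a connection with a diagonal or a strictly triangular matrix.
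\item There are a rational map $F$ from $\mathcal{W}$ to a projective curve $C$ and a meromorphic connection $N$ on $C$ such that $\mathcal{M}$ is projectively birationally equivalent to $F^*N$.
\end{enumerate}
\end{theorem}

The next proposition is the only place where we use that our categories do not contain all connections.

\begin{proposition}\label{prop:ranktwo}
Let $M$ be a connection of Laplace type and of rank two on $X$ with differential Galois group $\SL_2$. Assume that its exponential factors at $s\in S$ are $\pm q_s$, where $q=(q_s)\in P(X)$ and all $q_s$ are non-zero. Then $q$ is special.
\end{proposition}
\begin{proof}
The curve, the connection and the data in Definition \ref{def:geo} descend to a countable algebraically closed field $k_0$, which we embed into $\C$. For fixed $m$, the functions $h$ in Definition \ref{def:special} form a constructible subset, defined over $k_0$, of a finite dimensional space of functions. If this set has a complex point, it has a $k_0$-point. So we may assume that $k=\C$.

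\smallskip
\emph{Step 1: The deformation is a pullback.} The connection $M_\lambda$ of Lemma \ref{lem:deform} and its lift of $\delta$ are defined over a finite extension of $\C(\lambda)$, the function field of a smooth projective curve $B$. Together they define a flat meromorphic connection of rank two on the surface $\overline{X}\times B$. We apply Theorem \ref{thm:LPT} to its traceless part. This connection is irregular because $q_s\neq0$, and (a) is impossible because $M_\lambda$ has group $\SL_2$. We obtain a smooth projective curve $C$ and a meromorphic connection $N$ of rank two on $C$, both defined over $\C$, and a morphism
\[
F\colon\overline{X}_\Lambda\to C_\Lambda\qquad\text{with}\qquad \ad M_\lambda\simeq F^*\ad N\quad\text{over }\Lambda(X).
\]
In particular, $F$ is non-constant and $\ad N$ has group $\PGL_2$.

For $c\in C(\C)$, let $e_c\in\{1,2,\ldots,\infty\}$ be the order of the differential Galois group of $\ad N$ over the completion of $\C(C)$ at $c$. Thus $\ad N$ becomes trivial over the extension of degree $r$ of this completion if and only if $e_c$ is finite and divides $r$. As $M_\lambda$ has no singularities on $X_\Lambda$, a point of $X_\Lambda$ can only lie above $c$ if $e_c$ is finite, and then its ramification index is divisible by $e_c$. On the other hand, the points of $S$ are mapped to irregular singularities of $\ad N$. Hence
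\[
S=F^{-1}(\{c\in C(\C)\mid e_c=\infty\}).
\]

\smallskip
\emph{Step 2: The behaviour at a puncture.} Let $s\in S$, let $w\in\C(C)$ have a simple pole at $F(s)$ and set $W=F^*w$. The exponential factors of $\ad N$ at $F(s)$ are $0$ and $\pm2Q(w)$, where $Q$ is a non-zero element of $w\,\C[w]$ or of $w^{1/2}\,\C[w]$. Write $Q=\sum_j a_jw^j$ and let $\rho\in\frac12\Z_{>0}$ be its degree. In $\Lambda((\tau^{1/2}))$, on which $\delta$ acts coefficientwise, we have
\begin{equation}\label{eq:Q}
Q(W)=\pm\lambda q_s+O(1).
\end{equation}
Applying $\delta$ gives $Q'(W)\,\delta W=Q(W)+O(1)$. For some $b\in\C$ we have $\rho\,Q(w)/Q'(w)=w-b+O(w^{-1})$. Therefore
\begin{equation}\label{eq:local}
\rho\,\delta W=W-b+O(W^{-1})+O(W^{1-\rho})\qquad\text{at }s.
\end{equation}
In particular, $\delta W/W$ has the value $1/\rho$ at $s$. The numbers $\rho$ and $b$ only depend on $F(s)$ and $w$.

\smallskip
\emph{Step 3: The shape of $C$.} The derivation $\delta$ preserves all local rings of $\overline{X}_\Lambda$. So $\varphi\mapsto\delta(F^*\varphi)$, for local functions $\varphi$ on $C$, defines a global section of $F^*T_C$. By (\ref{eq:local}) this section is non-zero. At a point of ramification index $r$ above $c\in C(\C)$ it vanishes to order at least $r-1$, and $r-1\geq r(1-1/e_c)$ if $e_c$ is finite. If $e_c=\infty$, the point lies in $S$. Then $\delta$ preserves its maximal ideal and the order of vanishing is at least $r$. Comparing with the degree of $F^*T_C$, we find
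\[
\sum_{c\in C(\C)}\Big(1-\frac1{e_c}\Big)\leq 2-2g_C,
\]
where $g_C$ is the genus of $C$. As some $e_c$ is infinite, $C=\P^1$. From now on $w$ is a coordinate on $C$ such that $e_\infty=\infty$, and $\rho$ and $b$ refer to the point $\infty$. After an affine change of $w$, the remaining points with $e_c>1$ are as in one of the following three cases.

Suppose that $e_0=\infty$. Then $W$ is a unit on $X_\Lambda$. By Step 2, applied to $w$ and to $1/w$, the function $\delta W/W$ has a positive rational value at the poles of $W$ and a negative rational value at the zeros of $W$. But it has no poles on $\overline{X}_\Lambda$, so it is constant. This is a contradiction.

Suppose that $e_1=e_{-1}=2$. Then $W$ has a pole at every point of $S$. The function $(\delta W)^2/(W^2-1)$ is regular on $X_\Lambda$ and has the value $\rho^{-2}$ on $S$. So it is constant and
\[
(W+\rho\,\delta W)(W-\rho\,\delta W)=1.
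\]
The first factor has no zero on $X_\Lambda$ and has a pole at every point of $S$. This is again a contradiction.

Thus $e=e_0$ is finite and $e_c=1$ for $c\neq0,\infty$. The pullback of $\ad N$ along $y\mapsto y^e$ is an irreducible connection of rank three on $\A^1$ with irregularity $2\rho e$. So (\ref{eq:index}) shows that the integer $m=2\rho e$ is at least $3$.

\smallskip
\emph{Step 4: Conclusion.} Consider $\Delta=\rho\,\delta W-W\in\cO(X_\Lambda)$. If $e=1$, then $\rho\geq3/2$ and (\ref{eq:local}) shows that $\Delta$ is the constant $-b$. In this case we are free to replace $w$ by $w-b$, and then $\Delta=0$. If $e\geq2$ and $\Delta\neq0$, then $\Delta$ has at least $(1-1/e)\deg F$ zeros, located at the zeros of $W$. By (\ref{eq:local}) it has at most $\max(0,1-\rho)\deg F$ poles. This forces $\rho e\leq1$, contradicting $m\geq3$. So in all cases we may assume that $\delta W=W/\rho$.

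Now $W^j$ is an eigenvector of $\delta$ with eigenvalue $j/\rho$, while $\lambda q_s$ has eigenvalue $1$. Taking the component of eigenvalue $1$ in the polar part of (\ref{eq:Q}) gives $a_\rho W^\rho\equiv\pm\lambda q_s$ for all $s\in S$. The function
\[
h=\lambda^{-2}a_\rho^2\,W^{2\rho}\in\cO(X)\otimes_\C\Lambda
\]
is annihilated by $\delta$, so it lies in $\cO(X)$. Its zeros have multiplicities divisible by $2\rho e=m$, and $q_s$ is the polar part of one of its square roots at $s$.
\end{proof}

\subsection{Recovering the multiplication}

This section contains no differential equations. We show that the restriction found in Proposition \ref{prop:ranktwo} is strong enough to determine the ring structure of $\cO(X)$. We begin with a uniqueness statement.

\begin{lemma}\label{lem:unique}
Let $Y$ be a curve over $k'$ and let $V$ be a set with two distinguished elements $1$ and $v_0$. Let $\theta,\tilde\theta\colon V\to\cO(Y)$ be maps such that $\theta(1)=\tilde\theta(1)=1$ and $\theta(v_0)$ has a pole at every puncture of $Y$. Assume that for every puncture $y$ there are $\kappa_y,\tilde\kappa_y\in k'^\times$ with
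\[
\kappa_y\,\theta(v)\theta(w)\equiv\tilde\kappa_y\,\tilde\theta(v)\tilde\theta(w)\quad\text{at }y,\qquad\text{for all }v,w\in V.
\]
Then $\theta=\tilde\theta$ and $\kappa_y=\tilde\kappa_y$ for all $y$.
\end{lemma}
\begin{proof}
Comparing leading coefficients for $(v,w)=(v_0,1)$ and $(v,w)=(v_0,v_0)$ gives $\kappa_y=\tilde\kappa_y$. Taking $w=1$, we see that $c(v)=\tilde\theta(v)-\theta(v)$ has no poles, so it is constant. It follows that $c(v)\theta(w)+c(w)\theta(v)\equiv0$. For $v=w=v_0$ this gives $c(v_0)=0$, and then $w=v_0$ gives $c(v)=0$ for all $v$.
\end{proof}

\begin{proposition}\label{prop:ring}
Let $X$ and $X'$ be curves over $k$ and $k'$ whose sets of punctures are identified by a bijection. Let $\phi=(\phi_s)_{s\in S}\colon\cO(X)\to P(X')$ be an additive map such that
\begin{enumerate}[(i)]
\item $\pol_s(\phi_s(f))=\pol_s(f)$ for all $f\in\cO(X)$ and $s\in S$,
\item $\phi(u^2)$ is special for every $u\in\cO(X)$ that has a pole at every point of $S$.
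\end{enumerate}
Then there are a unique morphism of rings $\theta\colon\cO(X)\to\cO(X')$ and unique constants $\kappa_s\in k'^\times$ such that $\phi_s(f)\equiv\kappa_s\theta(f)$ for all $f\in\cO(X)$ and $s\in S$.
\end{proposition}
\begin{proof}
Uniqueness follows from Lemma \ref{lem:unique}. For the existence, we represent polar parts by polynomials in $\tau^{-1}$ without constant term. So $\phi_s$ becomes a $\Q$-linear map $\cO(X)\to K'_s=k'((\tau))$.

Let $d\geq4$ be so large that there are functions $u_0,v_0\in\cO(X)$ with pole order exactly $d$ and $d-1$, respectively, at every point of $S$. Let $V\subseteq\cO(X)$ be the space of functions all of whose pole orders are at most $d-1$. We regard it as a vector space over $\Q$. For $v\in V$ write
\[
\phi_s\big((u_0+v)^2\big)=a_s\,(1+\varepsilon_s(v)),\qquad a_s=\phi_s(u_0^2),\qquad \varepsilon_s(v)=a_s^{-1}\phi_s(2u_0v+v^2).
\]
By (i), $\ord(a_s)=-2d$ and $\varepsilon_s(v)=O(\tau)$.

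\smallskip
\emph{Step 1: Extracting roots uniformly in $v$.} By (ii), for every $v\in V$ there are $m\geq3$ and $h\in\cO(X')$, with zeros of multiplicities divisible by $m$, such that
\[
h=a_s^2\,(1+\varepsilon_s(v))^2\,(1+O(\tau^{2d}))\qquad\text{at every }s\in S.
\]
As $h$ has $4d|S|$ zeros, we have $m\leq4d|S|$. Adjoining an $m$-th root of $h$ gives an \'etale cover of $X'$ of degree at most $m$. There are only finitely many \'etale covers of bounded degree. So all these roots, for all $v$, lie in $\cO(Y)$ for one connected finite \'etale Galois cover $Y\to X'$.

For a puncture $y$ of $Y$ above $s$, let $K'_y$ be the completion at $y$, with the valuation extending that of $K'_s$. At $y$, an $m$-th root of $h$ is of the form
\[
\alpha_y\,(1+\varepsilon_s(v))^{2/m}\,(1+O(\tau^{2d})),\qquad\text{where }\alpha_y\in K'_y\text{ and }\alpha_y^m=a_s^2.
\]
Here the power is given by the binomial series. There are only finitely many tuples $(m,(\alpha_y)_y)$. For each of them set $\nu=4d/m=-\ord(\alpha_y)$ and
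\[
\mathcal{B}=\bigoplus_y K'_y/\{a\mid\ord(a)\geq2d-\nu\},\qquad
G\colon V\to\mathcal{B},\quad v\mapsto\big(\alpha_y(1+\varepsilon_s(v))^{2/m}\big)_y.
\]
Since $m\geq3$, we have $2d-\nu>0$. A function on $Y$ that vanishes at all punctures is zero, so $\cO(Y)$ embeds into $\mathcal{B}$. Only finitely many terms of the binomial series survive in $\mathcal{B}$. So $G$ is a polynomial map of $\Q$-vector spaces, that is, a finite sum $\sum_jG_j$ in which $G_j$ is the restriction to the diagonal of a $j$-linear map.

We have shown that $V$ is the union of the zero sets of the finitely many polynomial maps $V\to\mathcal{B}/\cO(Y)$ obtained in this way. One of these maps must vanish identically. Otherwise they would all be non-zero on some finite dimensional subspace, but $\Q^n$ is not covered by finitely many hypersurfaces. We fix a tuple $(m,(\alpha_y)_y)$ with $G(V)\subseteq\cO(Y)$. As $G(tv)=\sum_jt^jG_j(v)$ for all $t\in\Q$, we have $G_j(v)\in\cO(Y)$ for all $j$ and $v$.

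\smallskip
\emph{Step 2: We have $m=4$.} By (i), $\varepsilon_s(tv_0)=t\beta_s+t^2\gamma_s$ with $\ord(\beta_s)=1$ and $\ord(\gamma_s)=2$. Let $b_s,c_s\in k'^\times$ be the leading coefficients of $\beta_s,\gamma_s$ and expand
\[
p_s(x)=(1+b_sx+c_sx^2)^{2/m}=\sum_{j\geq0}p_{s,j}x^j.
\]
The $y$-component of $G_j(v_0)$ is the class of $\alpha_y\,(p_{s,j}\tau^j+O(\tau^{j+1}))$. If $j>\nu$, the function $G_j(v_0)$ therefore vanishes at all punctures of $Y$, so it is zero. If in addition $j<2d$, this implies $p_{s,j}=0$. As $\nu\leq4d/3<2d-2$, the consecutive coefficients $p_{s,2d-2}$ and $p_{s,2d-1}$ vanish. Logarithmic differentiation of $p_s$ gives the recurrence
\[
(j+1)\,p_{s,j+1}=\big(\tfrac2m-j\big)\,b_s\,p_{s,j}+\big(\tfrac4m-j+1\big)\,c_s\,p_{s,j-1}.
\]
So $p_s$ is a polynomial. Its $m$-th power has degree four and $m\geq3$. Hence $m=4$ and $\nu=d$.

\smallskip
\emph{Step 3: The map $G$ has degree one.} We now have $\alpha_y^2=\eta_ya_s$ with $\eta_y=\pm1$. At $y$, the function $G(v)$ has order $-d$ and differs from $\alpha_y(1+\varepsilon_s(v))^{1/2}$ by $O(\tau^d)$. Squaring gives
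\begin{equation}\label{eq:square}
\Big(\sum_jt^jG_j(v)\Big)^2\equiv\eta_y\big(\phi_s(u_0^2)+2t\,\phi_s(u_0v)+t^2\phi_s(v^2)\big)\qquad\text{at }y.
\end{equation}
This holds for all $t\in\Q$, hence coefficientwise in $t$. In particular, the coefficients of $t^j$ with $j\geq3$ on the left are constant functions.

Fix $v$ and abbreviate $G_j=G_j(v)$. Let $J$ be maximal with $G_J\neq0$ and let $i$ be maximal with $G_i$ non-constant. Such an $i$ exists because $G_0$ has poles. Suppose that $J\geq2$. The coefficient $G_J^2$ of $t^{2J}$ is constant, so $G_J\in k'^\times$ and $i<J$. The coefficient of $t^{J+i}$ is $2G_JG_i$ plus a constant. It is non-constant, so $J=2$ and $i=0$. Then the coefficient $2G_0G_2+G_1^2$ of $t^2$ has a pole at $y$, while the coefficient $2G_0G_1$ of $t$ has pole order at most $d$. By (\ref{eq:square}) and (i), the first statement says that $v$ has a pole at $s$ and the second says that it has none. This contradiction shows that $J\leq1$.

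\smallskip
\emph{Step 4: Construction of $\theta$.} The map $G_1\colon V\to\cO(Y)$ is additive, and by Step 3 the coefficient of $t^2$ in (\ref{eq:square}) gives $G_1(v)^2\equiv\eta_y\phi_s(v^2)$. Polarizing, we get
\[
G_1(v)G_1(w)\equiv\eta_y\phi_s(vw)\qquad\text{for all }v,w\in V.
\]
As $\phi(1)=0$, the function $G_1(1)$ is constant. As $\phi_s(v_0)\neq0$, it is non-zero. With $\theta=G_1/G_1(1)$ and $\kappa_y=\eta_yG_1(1)^2$ we have $\theta(1)=1$ and
\begin{equation}\label{eq:theta}
\phi_s(vw)\equiv\kappa_y\,\theta(v)\theta(w)\qquad\text{for all }v,w\in V.
\end{equation}
In particular, $\theta$ preserves pole orders. The conjugates of $\theta$ under the Galois group of $Y/X'$ satisfy (\ref{eq:theta}) with permuted constants. By Lemma \ref{lem:unique}, the map $\theta$ thus takes values in $\cO(X')$ and $\kappa_y=\kappa_s$ only depends on $s$. By the same lemma, the maps and constants obtained for different $d$ are compatible. Letting $d$ grow, we get an additive map $\theta\colon\cO(X)\to\cO(X')$ that satisfies (\ref{eq:theta}) for all $v,w\in\cO(X)$.

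It remains to see that $\theta$ is multiplicative. By (\ref{eq:theta}), the function $c(v,w)=\theta(vw)-\theta(v)\theta(w)$ has no poles, so it is constant. For $x\in\cO(X)$, (\ref{eq:theta}) also gives $\theta(vw)\theta(x)\equiv\theta(v)\theta(wx)$, that is,
\[
c(v,w)\,\theta(x)\equiv c(w,x)\,\theta(v).
\]
Choosing $x$ with $\pol_s(x)>\pol_s(v)$ yields $c(v,w)=0$.
\end{proof}

\subsection{Proof of the main result}

We state the main theorem in terms of categories, since this also covers semilinear isomorphisms. Note that a morphism of rings $\cO(X)\to\cO(X')$ maps $k$ into $k'$. Indeed, $f$ is constant if and only if $f-n$ is zero or a unit for every integer $n$.

\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be curves over $k$ and $k'$, and let $\mathcal{C}$ stand for $\Geo$ or $\Lap$. Every tensor equivalence $\Phi\colon\mathcal{C}(X)\to\mathcal{C}(X')$ determines an isomorphism of rings
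\[
\theta_\Phi\colon\cO(X)\to\cO(X').
\]
It only depends on the isomorphism class of $\Phi$ and is compatible with composition. If $\Phi$ is the transport of structure along an isomorphism of rings $\theta$, then $\theta_\Phi=\theta$.
\end{theorem}
\begin{proof}
The equivalence $\Phi$ preserves ranks and the dimensions of $\Hom(\one,M)$ and $\Ext^1(\one,M)$. Applying (\ref{eq:index}) first to $\one$ and then to $M$, we see that $\irr(\Phi M)=\irr(M)$ for all $M$.

For an object $L$ of rank one, let $q(L)\in P(X)$ be the tuple of its exponential factors. These tuples form a subgroup $A(X)$ of $P(X)$ that contains the polar parts of all $f\in\cO(X)$. For $q\in P(X)$ set $\deg q=\sum_s\pol_s(q_s)$, so that $\irr(L)=\deg q(L)$. Thus $A(X)$ is the group of isomorphism classes of objects of rank one modulo those of irregularity zero. Therefore $\Phi$ induces an isomorphism of groups $\phi\colon A(X)\to A(X')$ that preserves $\deg$.

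We next recover the punctures. For $q,r\in A(X)$ and all but finitely many integers $n$ we have $\deg(q+nr)=\sum_s\max(\pol_s q_s,\pol_s r_s)$. So $\phi$ also preserves
\[
\langle q,r\rangle=\sum_{s\in S}\min(\pol_s q_s,\pol_s r_s).
\]
For large $\ell$ and each $s\in S$, the Riemann-Roch theorem provides an element $r^{s,\ell}\in A(X)$ that is supported at $s$ and has pole order $\ell$. For fixed $\ell$, the elements $\phi(r^{s,\ell})$ have non-empty and pairwise disjoint supports. So $|S'|\geq|S|$, and by symmetry $|S'|=|S|$. It follows that $\phi(r^{s,\ell})$ is supported at a single point $s'$ and that $s\mapsto s'$ is a bijection. This bijection is independent of $\ell$ because $\langle r^{s,\ell},r^{s,\ell+1}\rangle>0$. We use it to identify $S$ with $S'$. For $q\in A(X)$ and $\ell$ large we then have
\begin{equation}\label{eq:pol}
\pol_s(q_s)=\langle q,r^{s,\ell}\rangle=\langle\phi(q),\phi(r^{s,\ell})\rangle=\pol_s(\phi(q)_s).
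\end{equation}
In particular, $\phi(q)_s$ only depends on $q_s$. We denote it by $\phi_s(q_s)$.

We check that the additive map $\cO(X)\to A(X)\to P(X')$ satisfies the hypotheses of Proposition \ref{prop:ring}. Hypothesis (i) is (\ref{eq:pol}). For (ii), let $u\in\cO(X)$ have a pole at every point of $S$, let $L=E^{u^2}$ and let $M_u$ be as in Lemma \ref{lem:weber}. An object of rank two has group $\SL_2$ if and only if its determinant is trivial and all its symmetric powers are irreducible. So $\Phi M_u$ has group $\SL_2$. Let $\pm p_s$ be its exponential factors at $s$, which a priori may be ramified, and set $q_s=\phi_s(u^2)$. The exponential factors of $M_u\otimes L$ are $0$ and $2u^2$, so $\irr(M_u\otimes L)=\irr(L)$. Applying $\Phi$ gives
\[
\sum_{s\in S}\big(\pol_s(q_s+p_s)+\pol_s(q_s-p_s)\big)=\sum_{s\in S}\pol_s(q_s).
\]
For each $s$, one of the two terms on the left is at least $\pol_s(q_s)$. The other one must therefore be zero, that is, $p_s=\pm q_s$. All $q_s$ are non-zero by (\ref{eq:pol}), and so $(q_s)_{s\in S}$ is special by Proposition \ref{prop:ranktwo}.

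Proposition \ref{prop:ring} now yields a unique morphism of rings $\theta_\Phi\colon\cO(X)\to\cO(X')$ such that $\phi_s(f)\equiv\kappa_s\theta_\Phi(f)$ for suitable $\kappa_s\in k'^\times$. It only depends on the isomorphism class of $\Phi$. By uniqueness, $\theta_\Phi=\theta$ if $\Phi$ is the transport of structure along $\theta$. If $\Psi\colon\mathcal{C}(X')\to\mathcal{C}(X'')$ is a second tensor equivalence, with local maps $\psi_s$ and constants $\kappa'_s$, then
\[
\psi_s(\phi_s(f))=\psi_s\big(\kappa_s\theta_\Phi(f)\big)\equiv\kappa_s'\,\theta_\Psi(\kappa_s)\cdot\theta_\Psi(\theta_\Phi(f)).
\]
As $\theta_\Psi(\kappa_s)$ is a non-zero constant, uniqueness gives $\theta_{\Psi\Phi}=\theta_\Psi\theta_\Phi$. Applying this to $\Phi$ and a quasi-inverse, in both orders, shows that $\theta_\Phi$ is an isomorphism.
\end{proof}

Because $\theta_\Phi$ is canonical, the base field need not be algebraically closed. For a smooth geometrically connected affine curve $X_0$ over any field of characteristic zero, let $\mathcal{C}(X_0)$ be the category of connections on $X_0$ whose base change to an algebraic closure lies in $\mathcal{C}$.

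\begin{corollary}\label{cor:anyfield}
Let $X_0$ and $X_0'$ be smooth geometrically connected affine curves over fields $k_0$ and $k_0'$ of characteristic zero. If $\mathcal{C}(X_0)$ and $\mathcal{C}(X_0')$ are tensor equivalent, then $X_0$ and $X_0'$ are isomorphic as schemes.
\end{corollary}
\begin{proof}
We identify $k_0=\End(\one)$ with $k_0'$ by means of the equivalence and choose an algebraic closure $k$. For a finite extension $k_1$ of $k_0$, the category $\mathcal{C}(X_{0,k_1})$ is the category of $k_1$-modules in $\mathcal{C}(X_0)$, and $\mathcal{C}(X_{0,k})$ is the direct limit of these categories. So the given equivalence extends to a tensor equivalence $\Phi\colon\mathcal{C}(X_{0,k})\to\mathcal{C}(X'_{0,k})$ that commutes up to isomorphism with the action of $\Gal(k/k_0)$. By Theorem \ref{thm:main}, the isomorphism $\theta_\Phi$ commutes with $\Gal(k/k_0)$. It therefore restricts to an isomorphism $\cO(X_0)\to\cO(X_0')$ of the rings of invariants.
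\end{proof}

\subsection{Consequences for proalgebraic groups}

Finally, we translate Theorem \ref{thm:main} into the statements of the introduction.

\begin{corollary}\label{cor:groups}
Let $X$ and $X'$ be curves over $k$. Every isomorphism $\Pi_X\simeq\Pi_{X'}$ of proalgebraic groups over $k$ induces an isomorphism of schemes $X\simeq X'$. Conversely, if $k=\C$ and the schemes $X$ and $X'$ are isomorphic, then $\Pi_X$ and $\Pi_{X'}$ are isomorphic over $\C$. The same holds for $\Pi^{\Lap}$ in place of $\Pi$.
\end{corollary}
\begin{proof}
An isomorphism of the groups gives a tensor equivalence of their categories of representations, to which Theorem \ref{thm:main} applies.

Conversely, let $k=\C$. An isomorphism of rings $\cO(X)\to\cO(X')$ restricts to an automorphism $\sigma$ of $\C$. Transport of structure is a $\sigma$-semilinear tensor equivalence $\mathcal{C}(X)\to\mathcal{C}(X')$. By Lemma~\ref{lem:betti}, the functor $T_{1,\sigma^{-1}}$ restricts to an autoequivalence of $\mathcal{C}(X')$. The first functor twists the fibres at corresponding points by $\sigma$ and the second twists them by $\sigma^{-1}$. So their composite is a $\C$-linear tensor equivalence that respects fibre functors, and it induces an isomorphism of the tannakian groups.
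\end{proof}

\begin{corollary}\label{cor:line}
Let $S$ and $S'$ be non-empty finite subsets of $\P^1(k)$. If $\Pi_{\P^1\smallsetminus S}$ and $\Pi_{\P^1\smallsetminus S'}$ are isomorphic, then $S'=\gamma(\sigma(S))$ for some automorphism $\sigma$ of $k$ and some $\gamma\in\PGL_2(k)$. For $k=\C$ the converse holds. The same is true for $\Pi^{\Lap}$.
\end{corollary}
\begin{proof}
An isomorphism of schemes $\P^1\smallsetminus S\simeq\P^1\smallsetminus S'$ amounts to an automorphism $\sigma$ of $k$ and a $k$-isomorphism $\P^1\smallsetminus\sigma(S)\simeq\P^1\smallsetminus S'$. The latter is given by a M\"obius transformation. So the claim follows from Corollary \ref{cor:groups}.
\end{proof}

\begin{thebibliography}{vdPS}

\bibitem[BW]{BW} J. Bell and M. Wibmer, \emph{A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann-Hilbert correspondence}, arXiv:2610.38919.

\bibitem[DK1]{DK} A. D'Agnolo and M. Kashiwara, \emph{Riemann-Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES 123 (2016), 69--197.

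\bibitem[DK2]{DK2} A. D'Agnolo and M. Kashiwara, \emph{A microlocal approach to the enhanced Fourier-Sato transform in dimension one}, Adv. Math. 339 (2018), 1--59.

\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Mathematics 163, Springer, 1970.

\bibitem[DL]{DL} K. Diarra and F. Loray, \emph{Classification of algebraic solutions of irregular Garnier systems}, Compos. Math. 156 (2020), 881--907.

\bibitem[FJ]{FJ} J. Fres\'an and P. Jossen, \emph{Exponential motives}, book manuscript.

\bibitem[Ha]{Ha} D. Harbater, \emph{Galois groups with prescribed ramification}, Contemp. Math. 174 (1994), 35--60.

\bibitem[Ka]{Ka} N. Katz, \emph{On the calculation of some differential Galois groups}, Invent. Math. 87 (1987), 13--61.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Holonomic $\mathcal{D}$-modules and positive characteristic}, Jpn. J. Math. 4 (2009), 1--25.

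\bibitem[LPT]{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016), 263--308.

\bibitem[Ma]{Ma} B. Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progress in Mathematics 96, Birkh\"auser, 1991.

\bibitem[vdPS]{vdPS} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Sa]{Sa} C. Sabbah, \emph{Irregular Hodge theory} (with the collaboration of J.-D. Yu), M\'em. Soc. Math. Fr. 156 (2018).

\bibitem[SW]{SW} T. Serafini and M. Wibmer, \emph{The regular singular inverse problem in differential Galois theory}, arXiv:2501.07993.

\bibitem[Ta]{Ta} A. Tamagawa, \emph{On the fundamental groups of curves over algebraically closed fields of characteristic $>0$}, Internat. Math. Res. Notices (1999), no. 16, 853--873.

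\bibitem[Wa]{Wa} Q. Wang, \emph{A note on Hodge theoretic anabelian geometry}, arXiv:2603.05968.

\end{thebibliography}

\end{document}
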